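\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\hC}{\widehat{\CC}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Cal}{\mathcal}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\demo}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{The Ray Impressions of Neutral Quadratic Julia Sets
\thanks{{\it 2020 Math Subject Classification} 37F10, 37F20, 37F50, 54F15
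\newline
{\it Key words.} Cremer point, Siegel disk, impression, hedgehog,
indecomposable continuum}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the impressions of the external rays of a quadratic polynomial with
an irrationally neutral fixed point. For every rotation number, we show that
the impression is a single point for all rational angles, and for all angles
outside a set of Hausdorff dimension zero. It follows that the ``red dwarf''
Julia sets of Blokh and Oversteegen do not exist in degree two. It also
follows that no quadratic Julia set is an indecomposable continuum, which
answers the quadratic case of a question of Mayer and Rogers.
\end{abstract}

\section{Introduction}\label{s1}

Let $f(z)=z^2+c$ have connected Julia set $\Cal{J}$ and filled Julia set
$\Cal{K}$. Write $\TT=\RR/\ZZ$ and $\HH=\{w\in\CC:\im w<0\}$. The B\"ottcher
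coordinate gives a holomorphic covering
\beq
b:\HH\longrightarrow\CC\setminus\Cal{K},\quad
b(w+1)=b(w),\quad f(b(w))=b(2w),
\label{1.1}
\eeq
with $b(w)e^{-2\pi iw}\to1$ as $\im w\to-\infty$. It takes the vertical line
over $t$ to the external ray of angle $t$. The {\it impression} $I_t$ is the
set of all limits of sequences $b(w_k)$ with $w_k\to t$. Each $I_t$ is a
point or a larger continuum, and
\beq
f(I_t)\subset I_{2t},\qquad \bigcup_{t\in\TT}I_t=\Cal{J},\qquad
\{(t,z):z\in I_t\}\ \text{is closed}.
\label{1.2}
\eeq
The set $\Cal{J}$ is locally connected exactly when every $I_t$ is a point;
see \S\S17--18 of \cite{Mil}. We ask how many impressions are points when
local connectivity fails, as it always does in the presence of a Cremer point.

Our first theorem uses an idea of Hawkins and Taylor \cite{HT}. They observed
that a compact forward invariant subset of $\Cal{J}$ is either null for the
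measure of maximal entropy or equal to $\Cal{J}$. To show that the boundary
of a Fatou component is null, it is therefore enough to separate it from one
piece of $\Cal{J}$, and they do this with two external rays. We apply the
same dichotomy on the circle of angles. There $f$ is replaced by the doubling
map $D(t)=2t$, and the measure of maximal entropy by Lebesgue measure $m$.
The outcome is that a single good angle suffices.

\begin{theorem}\label{t1.1}
Assume $0\in\Cal{J}$, let $P$ be the closure of $\{f^n(0):n\ge1\}$, and set
\beq
A_P=\{t\in\TT:I_t\cap P\neq\emptyset\}.
\label{1.3}
\eeq
Then $I_t$ is a point whenever the sequence $D^n(t)$ has a limit point outside
$A_P$. Consequently either $A_P=\TT$, or $I_t$ is a point for $m$-almost
every $t$.
\end{theorem}

The measure theory we need is Lemma 1.2 of \cite{HT}, in the following form.

\begin{lemma}\label{l1.2}
Let $\nu$ be a $D$-invariant Borel probability measure on $\TT$, and let $E$
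be a closed set with $D(E)\subset E$. Then
\beq
\nu\Bigl(\,\bigcup_{n\ge0}D^{-n}(E)\Bigr)=\nu(E).
\label{1.4}
\eeq
If $\nu$ is ergodic and has full support, then $\nu(E)=0$ or $E=\TT$.
\end{lemma}

\demo
The sets $D^{-n}(E)$ increase and have equal measure, which gives
\eqref{1.4}. Their union is its own preimage, so in the ergodic case $\nu(E)$
is $0$ or $1$. A closed set of full measure contains the support of $\nu$.
\qed

For a nonempty closed set $A\subset\TT$ and $\delta>0$, put
\beq
\aligned
S(A)&=\{t:\dist(D^n(t),A)\to0\},\\
A^\delta&=\{t:\dist(D^n(t),A)\le\delta\ \text{ for all }n\ge0\}.
\endaligned
\label{1.5}
\eeq
Then $A^\delta$ is closed and forward invariant, and
\beq
S(A)\subset\bigcup_{n\ge0}D^{-n}(A^\delta).
\label{1.6}
\eeq

\noindent{\it Proof of Theorem \ref{t1.1}.\ }
For $s\in\RR$ and $\varepsilon>0$, let $Q(s,\varepsilon)$ be the closure of
$b(\{w\in\HH:|w-s|<\varepsilon\})$. These continua decrease to $I_s$ as
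$\varepsilon\to0$.

Let $s\notin A_P$ be a limit point of $D^n(t)$. The bounded components of
$\CC\setminus I_s$ lie in the interior of $\Cal{K}$, whereas
$P\subset\Cal{J}$. So the union of $I_s$ with these components is a
non-separating continuum disjoint from $P$. It has a bounded, simply
connected neighborhood $V$ disjoint from $P$. Fix $\varepsilon$ with
$Q(s,\varepsilon)\subset V$. For infinitely many $n$ we have
$\dist(D^n(t),s)<\varepsilon/2$, and then
\beq
Q(t,2^{-n-1}\varepsilon)\subset h_n(Q(s,\varepsilon))
\label{1.7}
\eeq
for some univalent branch $h_n$ of $f^{-n}$ on $V$.

The $h_n$ are uniformly bounded. Suppose a subsequence had a non-constant
limit $h$, and take $z\in I_s$. Then $h(z)\in\Cal{J}$, and a fixed
neighborhood of $h(z)$ lies in $h_n(V)$ for infinitely many $n$. No point of
this neighborhood escapes to $\infty$, which is impossible. So every limit is
constant, and \eqref{1.7} shows that $I_t$ is a point.

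By \eqref{1.2}, $A_P$ is closed. If $A_P\neq\TT$, then $A_P^\delta\neq\TT$
for small $\delta$. Lemma \ref{l1.2} and \eqref{1.6} give $m(S(A_P))=0$.
\qed

For Cremer points, a closely related dichotomy is due to Blokh and
Oversteegen \cite{BO1}, \cite{BO2}. They call the Julia set of a quadratic
polynomial with a Cremer fixed point a {\it red dwarf} if every impression
contains that point, and {\it solar} otherwise. A red dwarf is nowhere
connected im kleinen. (A space is {\it connected im kleinen} at $x$ if $x$
has arbitrarily small connected neighborhoods, not necessarily open.) In a
solar Julia set, every angle with dense orbit has a one-point impression.
Blokh, Buff, Ch\'eritat and Oversteegen \cite{BBCO} produced solar examples,
for specially constructed rotation numbers. These papers leave open whether
red dwarfs exist.

An older question, raised by Mayer and Rogers \cite{MR} and pursued in
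\cite{CMR}, is whether a polynomial Julia set can be an {\it indecomposable}
continuum, that is, one which is not the union of two proper subcontinua. In
degree two, the unresolved case is that of a Cremer or Siegel fixed point.
For almost every rotation number, $\Cal{J}$ is locally connected by
\cite{Pet} and \cite{PZ}, but those results do not reach any Cremer point.

We settle both questions in degree two. Our main result places no arithmetic
condition on the rotation number.

\begin{theorem}\label{t1.3}
Assume $f$ has a fixed point with multiplier $e^{2\pi i\theta}$, where
$\theta$ is irrational. There is a set $\Cal{E}\subset\TT$, of Hausdorff
dimension zero and containing no rational angle, such that the following
holds for every $t\notin\Cal{E}$. The impression $I_t$ is a single point,
this point lies in no other impression, and $\Cal{J}$ is connected im kleinen
at it.
\end{theorem}

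\begin{corollary}\label{c1.4}
Every quadratic Julia set with a Cremer fixed point is solar. It is connected
im kleinen at each repelling periodic point.
\end{corollary}

\begin{corollary}\label{c1.5}
For every quadratic polynomial with connected Julia set, $I_t$ is a point for
almost every $t$, and $\Cal{J}$ is a decomposable continuum.
\end{corollary}

The one deep input to Theorem \ref{t1.3} is the existence of the mother
hedgehog $H$, proved by Dudko and Lyubich \cite{DL}. It is an invariant
continuum that contains $P$. Its existence does not by itself control any
impression, since a ray far from $H$ could have nearby rays that wind around
$H$ and accumulate on it.

In \S\ref{s2} we arrange that the critical point does not separate $H$. In
\S\ref{s3} we show that $f$ acts on the prime ends of $H$ as a circle
homeomorphism without periodic points. In \S\ref{s4} we bound the winding of
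all external rays around $H$, determine which impressions can meet $H$, and
prove the results stated above. An appendix gives examples. Both questions
remain open in higher degree, and we make no claim there.

\section{Mother hedgehogs}\label{s2}

From here through the proof of Theorem \ref{t1.3}, $f$ has a fixed point
$\alpha$ with multiplier $e^{2\pi i\theta}$, $\theta$ irrational. By a
theorem of Ma\~n\'e \cite{Man},
\beq
\text{the critical point $0$ lies in $\Cal{J}$ and is recurrent.}
\label{2.1}
\eeq
It is then recurrent under every iterate of $f$, and it is not periodic. A
quadratic polynomial has at most one non-repelling cycle in $\CC$, so the
classification of Fatou components gives:
\beq
\text{every interior point of $\Cal{K}$ eventually lands in a Siegel disk
about $\alpha$.}
\label{2.2}
\eeq
In the Cremer case this means that $\Cal{K}$ has no interior.

A continuum in $\CC$ is {\it full} if its complement is connected. We call a
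full continuum $H$ a {\it mother hedgehog} if
\beq
\alpha\in H,\quad 0\in H,\quad\text{and $f:H\to H$ is a homeomorphism.}
\label{2.3}
\eeq
The name is from Childers \cite{Chi}, whose work builds on that of
P\'erez-Marco \cite{PM}. We use only the following part of the results of
\cite{DL}.

\begin{theorem}[Dudko--Lyubich]\label{t2.1}
Every quadratic polynomial with an irrationally neutral fixed point has a
mother hedgehog.
\end{theorem}

Given $H$, let $h$ be the restriction of $f$ to $H$, and set $c_j=h^j(0)$ for
$j\in\ZZ$. These points are distinct from each other and from $\alpha$, and
$c_1=c$.

\begin{proposition}\label{p2.2}
There is a mother hedgehog $H$ such that $H\setminus\{0\}$ is connected.
\end{proposition}

\demo
The intersection of a decreasing chain of mother hedgehogs is again one, so
Zorn's lemma provides a minimal mother hedgehog $H$. Suppose
$H\setminus\{0\}$ is the disjoint union of nonempty relatively open sets $Y$
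and $Y'$, with $\alpha\in Y'$. Put $Y_j=h^j(Y)$. Then
$\overline{Y}_j=Y_j\cup\{c_j\}$ and $H\setminus Y_j$ are continua. We claim
that
\beq
c_k\notin Y_j\quad\text{for all }j,k\in\ZZ.
\label{2.4}
\eeq

We may take $j=0$. Suppose $c_k\in Y_0$, so $k\neq0$. The continuum
$H\setminus Y_0$ omits $c_k$ and contains $\alpha$, so it is disjoint from
$Y_k$. Hence $h^k(\overline{Y}_0)=\overline{Y}_k\subset Y_0$. If $k>0$, all
the points $c_{nk}$, $n\ge1$, lie in the compact set $\overline{Y}_k$, which
omits $0$. If $k=-l<0$, then $\overline{Y}_0\subset Y_l$, so
$Y_l\subset Y_{nl}$ for $n\ge1$. In this case $Y_l$ is a neighborhood of $0$
in $H$ that contains none of the points $c_{nl}$. Either way $0$ is not
recurrent under $f^{|k|}$, contrary to \eqref{2.1}. This proves \eqref{2.4}.

For $j\neq k$, the continuum $\overline{Y}_k$ omits $c_j$ and is not
contained in $Y_j$, so it is disjoint from $Y_j$. Thus the sets
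$\overline{Y}_j$ are pairwise disjoint. Collapsing $\overline{Y}_j$ to $c_j$
for $|j|\le N$ retracts $H$ onto $H\setminus\bigcup_{|j|\le N}Y_j$, which is
therefore a continuum. So is the decreasing intersection
\beq
H^*=H\setminus\bigcup_{j\in\ZZ}Y_j,
\label{2.5}
\eeq
and $H^*$ satisfies \eqref{2.3}. Since $H$ is full, a bounded component of
$\CC\setminus H^*$ would lie in $H$, hence in a single $Y_j$. Its boundary
would then lie in $\overline{Y}_j\cap H^*=\{c_j\}$, which is absurd. So $H^*$
is a mother hedgehog smaller than $H$, a contradiction.
\qed

We fix such an $H$ from now on. Note that $P\subset H\subset\Cal{K}$. Since
$f(z)=f(-z)$ and $h$ is bijective,
\beq
f^{-1}(H)=H\cup(-H),\qquad H\cap(-H)=\{0\}.
\label{2.6}
\eeq
Let us say that a set $Q\subset\CC\setminus H$ {\it ends at} $a\in H$ if $Q$
is connected and $\overline{Q}\cap H=\{a\}$. By Proposition \ref{p2.2}, the
set $Z_0=(-H)\setminus\{0\}$ ends at $0$.

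\begin{lemma}\label{l2.3}
For each $k\ge1$ there is a set $Z_k$ that ends at $c_{-k}$, with
$f(Z_k)=Z_{k-1}$.
\end{lemma}

\demo
Put $B_0=-H$. Suppose $B_{k-1}$ is a full continuum that meets $H$ only at
$c_{1-k}$. Then $B_{k-1}$ omits the critical value $c_1$, and so does some
simply connected neighborhood of it. Let $B_k$ be the image of $B_{k-1}$ under
the branch of $f^{-1}$ that takes $c_{1-k}$ to $c_{-k}$. It is a full
continuum. Since $f(B_k\cap H)\subset B_{k-1}\cap H$, it meets $H$ only at
$c_{-k}$. The set $Z_k=B_k\setminus\{c_{-k}\}$ is homeomorphic to $Z_0$, so it
is connected.
\qed

\section{The external circle map}\label{s3}

P\'erez-Marco \cite{PM} associated an analytic circle diffeomorphism with an
invariant continuum near which the map is univalent. We adapt his
construction to $H$, which contains a critical point. We assume no regularity
of $H$.

Let $\varphi$ map $\CC\setminus H$ conformally onto $\{|\zeta|>1\}$, with
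$\varphi(z)/z$ tending to a positive limit at $\infty$. Set
\beq
p:\HH\longrightarrow\CC\setminus H,\qquad p(w)=\varphi^{-1}(e^{2\pi iw}).
\label{3.1}
\eeq
This identifies $\CC\setminus H$ with the cylinder $\HH/\ZZ$, whose boundary
is $\TT$. A set $Q\subset\CC\setminus H$ {\it reaches} $x\in\TT$ if $x$ lies
in the closure of $Q$ in the closed cylinder. A set that ends at a point of
$H$ reaches at least one $x$. The image under $p$ of the vertical line over
$x$ is the {\it $H$-ray} at $x$. The theorems of Fatou and of F.~and
M.~Riesz (cf.~\cite{Mil}, \S17) give:
\beq
\text{for each $a\in H$, almost every $H$-ray lands at a point other than $a$.}
\label{3.2}
\eeq

\begin{lemma}\label{l3.1}
If $Q$ ends at $a$, $Q'$ ends at $a'$, and both sets reach $x$, then $a=a'$.
\end{lemma}

\demo
By Wolff's length--area lemma (cf.~\cite{Pom}, \S2.2), there are radii
$r_k\to0$ such that the arcs $p(\{w\in\HH:|w-x|=r_k\})$ have Euclidean length
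tending to $0$. These arcs tend to $H$. For large $k$ they meet both $Q$ and
$Q'$, since these sets are connected. So they converge both to $a$ and to
$a'$.
\qed

\begin{lemma}\label{l3.2}
The set $Z_0$ reaches exactly one point $x_0\in\TT$.
\end{lemma}

\demo
As $c\in H$, the map $f:\CC\setminus f^{-1}(H)\to\CC\setminus H$ is an
unbranched double cover. Each component of its domain is unbounded, so the
domain is connected.

Suppose $Z_0$ reaches two points $x\neq x'$. By \eqref{3.2}, each of the two
arcs between them contains a point whose $H$-ray lands away from $0$. By
\eqref{2.6}, these two rays have tails in $\CC\setminus f^{-1}(H)$. Joining
the tails inside this domain, we obtain a crosscut of the disk
$\hC\setminus H$ that avoids $Z_0$ and separates $x$ from $x'$. This is
impossible, since $Z_0$ is connected.
\qed

We also write $x_0$ for a fixed real representative. The domain
$\CC\setminus f^{-1}(H)$ is conformally a punctured disk, and a large circle
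generates both its fundamental group and that of $\CC\setminus H$. Hence
\beq
W=p^{-1}(\CC\setminus f^{-1}(H))=\HH\setminus p^{-1}(Z_0)
\label{3.3}
\eeq
is connected and simply connected, and $f$ lifts to a conformal isomorphism
\beq
F:W\longrightarrow\HH,\qquad p\circ F=f\circ p,\qquad F(w+1)=F(w)+2.
\label{3.4}
\eeq
Since $\varphi(f(z))/\varphi(z)^2$ has a positive limit at $\infty$, we can
choose the lift so that
\beq
\re(F(w)-2w)\to0\quad\text{as }\im w\to-\infty.
\label{3.5}
\eeq

If $x\in\RR\setminus(x_0+\ZZ)$, a half-disk about $x$ lies in $W$. As $w$
tends to $\RR$ in this half-disk, $p(w)$ and $f(p(w))$ tend to $H$, so
$\im F(w)\to0$. By the reflection principle, $F$ extends holomorphically
across $\RR\setminus(x_0+\ZZ)$. It is real there, and its derivative is
positive because $F(W)\subset\HH$. Thus $F$ induces an increasing local
diffeomorphism $g:\TT\setminus\{x_0\}\to\TT$.

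\begin{proposition}\label{p3.3}
The map $g$ extends to an orientation preserving homeomorphism of $\TT$. It
has a lift $G:\RR\to\RR$ such that
\beq
F(x)=G(x)+\lfloor x-x_0\rfloor\quad\text{for }x\in\RR\setminus(x_0+\ZZ).
\label{3.6}
\eeq
\end{proposition}

\demo
Call $\xi\in\TT$ {\it ordinary} if the $H$-ray at $\xi$ lands at a point
$a\neq c$. In that case $a'=h^{-1}(a)$ is different from $0$, so $f$ is
injective near $a'$. By \eqref{3.2}, almost every $\xi$ is ordinary.

Suppose $g$ is not injective. Then all points of some interval have two
preimages, so an ordinary $\xi$ does. The corresponding local inverses of $F$
yield two disjoint arcs in $\CC\setminus H$ that tend to $H$, each mapped by
$f$ onto the same tail of the $H$-ray at $\xi$. Both arcs converge to $a'$,
the only preimage of $a$ in $H$. This contradicts the injectivity of $f$ near
$a'$.

Next take any ordinary $\xi$. The local inverse of $f$ that takes $a$ to $a'$
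carries a tail of the $H$-ray at $\xi$ to an arc ending at $a'$. This arc
reaches some $x$. Lemma \ref{l3.1}, applied to the arc and $Z_0$, gives
$x\neq x_0$. By continuity, $g(x)=\xi$.

So $g$ maps $\TT\setminus\{x_0\}$ injectively onto an open arc of full
measure, and it extends to a homeomorphism. Let $G$ be the lift that agrees
with $F$ on $(x_0,x_0+1)$. Then \eqref{3.6} follows from \eqref{3.4} and
$G(x+1)=G(x)+1$.
\qed

\begin{proposition}\label{p3.4}
The homeomorphism $g$ has no periodic point. Hence the translation number
$\rho$ of $G$ is irrational.
\end{proposition}

\demo
We first treat $x_0$. For $k\ge1$, the set $Z_k$ of Lemma \ref{l2.3} does not
reach $x_0$, by Lemma \ref{l3.1}. So if $Z_k$ reaches $x$, then $Z_{k-1}$
reaches $g(x)$. By induction $Z_0$ reaches $g^k(x)$, that is, $g^k(x)=x_0$.
Since $x\neq x_0$, we get $g^{-k}(x_0)\neq x_0$. Thus $x_0$ is not periodic.

Now suppose $g^q$ has a fixed point. Consider the arc that contains $x_0$ in
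the complement of the fixed point set. Under $g^q$, the points of this arc
converge to one of its endpoints, say $y$. The orbit of $y$ avoids $x_0$, so
the map induced by $f^q$ on the cylinder extends holomorphically to a
neighborhood of $y$. It fixes $y$ and attracts a real interval adjacent to
$y$. Hence $y$ is attracting, or parabolic with multiplier $1$. In both cases
an open set that meets $\TT$ is attracted to $y$ within this neighborhood.

The part of that open set inside the cylinder gives a nonempty open set
$\Cal{O}\subset\CC\setminus H$ such that, for $z\in\Cal{O}$,
\beq
f^{qn}(z)\notin H\ \text{ for all }n,\qquad \dist(f^{qn}(z),H)\to0.
\label{3.7}
\eeq
In particular $\Cal{O}\subset\Cal{K}$. By \eqref{2.2}, some $f^{qn}(z)$ lies
in a Siegel disk, and so is recurrent under $f^q$. This contradicts
\eqref{3.7}.
\qed

\section{The winding of external rays}\label{s4}

We now compare the two coverings $b$ and $p$. Since $H\subset\Cal{K}$, there
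is a holomorphic map $\Phi:\HH\to W$ with
\beq
p\circ\Phi=b,\qquad \Phi(w+1)=\Phi(w)+1.
\label{4.1}
\eeq
We choose it so that $\re(\Phi(w)-w)\to0$ as $\im w\to-\infty$. Both
$F(\Phi(w))$ and $\Phi(2w)$ are lifts of $b(2w)$, so \eqref{3.5} gives
\beq
F(\Phi(w))=\Phi(2w).
\label{4.2}
\eeq
Along an external ray, the change in $\re\Phi$ counts turns around $H$. The
next result bounds this count uniformly over all rays. Its last step is the
classical shadowing argument for semiconjugacies to an expanding map; cf.~\cite{Fra}.

\begin{proposition}\label{p4.1}
There is a constant $M$ such that
\beq
|\re\Phi(w)-\re w|\le 2M\quad\text{for all }w\in\HH.
\label{4.3}
\eeq
\end{proposition}

\demo
We first find $M$ such that
\beq
\bigl|\re F^{-1}(w)-\tfrac12\re w\bigr|\le M\quad\text{for all }w\in\HH.
\label{4.4}
\eeq
Take $x\in(x_0,x_0+1)$, set $\xi=F(x)$, and let $L\subset\HH$ be the vertical
line over $\xi$. The arc $\Gamma=F^{-1}(L)$ tends to $x$ at one end. At the
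other end it tends to $\infty$, with real part tending to $\xi/2$. So
$\Gamma$ is a crosscut of $\HH$ on which $|\re w|\le C$, for some $C$.

Let $\Sigma$ be the open strip between $L$ and $L+2$. Its image
$F^{-1}(\Sigma)$ is connected, and it avoids all the crosscuts
$\Gamma+k=F^{-1}(L+2k)$, $k\in\ZZ$. Pick $w_1$ in this image and an integer
$k>C+|\re w_1|$. The crosscuts $\Gamma\pm k$ separate $w_1$ from the points
of $\HH$ with $|\re w|>k+C$. Hence $\re F^{-1}$ is bounded on $\Sigma\cup L$.
The left side of \eqref{4.4} has period $2$, so \eqref{4.4} follows.

Put $\Delta(w)=\re\Phi(w)-\re w$. Since $\Phi(w)=F^{-1}(\Phi(2w))$, we get
\beq
|\Delta(w)|\le M+\tfrac12|\Delta(2w)|.
\label{4.5}
\eeq
Iterating, $|\Delta(w)|\le2M+2^{-n}|\Delta(2^nw)|$, and the last term tends
to $0$.
\qed

\begin{proposition}\label{p4.2}
If the forward orbit of $z\in\Cal{J}$ avoids $H$, then $z$ lies in exactly
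one impression.
\end{proposition}

\demo
Suppose $w_k\to t$ and $w_k'\to t'$, with $b(w_k)\to z$ and $b(w_k')\to z$.
By \eqref{4.3}, after passing to subsequences, $\Phi(w_k)$ and $\Phi(w'_k)$
converge to points of $p^{-1}(z)$. Adding an integer to $t'$ and to the
$w_k'$, we may assume that they have the same limit $\zeta$. The orbit of $z$
avoids $f^{-1}(H)$, so each iterate $F^j$ is defined and continuous near
$\zeta$. By \eqref{4.2}, both $\Phi(2^jw_k)$ and $\Phi(2^jw_k')$ tend to
$F^j(\zeta)$. Then \eqref{4.3} gives $|2^jt-2^jt'|\le4M$ for all $j$, so
$t=t'$.
\qed

It remains to locate the closed set
\beq
A=\{t\in\TT:I_t\cap H\neq\emptyset\}.
\label{4.6}
\eeq
For $e\in[x_0,x_0+1)$ and $j\ge0$, put
\beq
\varepsilon_j(e)=\lfloor G^{j+1}(e)-x_0\rfloor-\lfloor G^j(e)-x_0\rfloor.
\label{4.7}
\eeq
These integers lie in $\{\ell,\ell+1\}$, where
$\ell=\lfloor G(x_0)-x_0\rfloor$. Let $\Cal{W}_n$ be the set of binary words
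$(\varepsilon_0(e)-\ell,\dots,\varepsilon_{n-1}(e)-\ell)$. Each function
$\lfloor G^j(e)-x_0\rfloor$ has at most one jump on $[x_0,x_0+1)$. Also
$|G^n(e)-e-n\rho|<1$. Hence
\beq
\aligned
&\text{$\Cal{W}_n$ has at most $n+1$ elements, and}\\
&\text{each has digit sum within $2$ of $n(\rho-\ell)$.}
\endaligned
\label{4.8}
\eeq
Let $\Cal{C}$ be the set of angles that have a binary expansion in which, for
every $n$, all blocks of length $n$ belong to $\Cal{W}_n$. (These are the
Sturmian angles of slope $\rho-\ell$; cf.~\cite{BS}.) The set $\Cal{C}$ is
closed and forward invariant. By \eqref{4.8} and Proposition \ref{p3.4},
\beq
h_{\rm top}(D|_{\Cal{C}})=0,\quad\text{and $\Cal{C}$ contains no rational
angle,}
\label{4.9}
\eeq
since an eventually periodic expansion has rational digit frequency.

\begin{proposition}\label{p4.3}
We have $A\subset\bigcup_{n\ge0}D^{-n}(\Cal{C})$.
\end{proposition}

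\demo
Take $z\in I_t\cap H$, and put $z_j=f^j(z)$. We are free to replace $t$ and
$z$ by their images under an iterate. Since $0$ is not periodic, we may thus
assume $z_j\neq0$ for all $j\ge0$.

Choose $w_k\to t$ with $b(w_k)\to z$, and set $\zeta_{k,j}=\Phi(2^jw_k)$.
Then $p(\zeta_{k,j})\to z_j\in H$, so $\im\zeta_{k,j}\to0$ as $k\to\infty$.
By \eqref{4.3} and a diagonal argument, we may assume that for every $j$,
\beq
\zeta_{k,j}\to\xi_j\in\RR,\qquad |\xi_j-2^jt|\le2M.
\label{4.10}
\eeq

We claim that $\xi_{j+1}=g(\xi_j)$ in $\TT$. If $\xi_j\neq x_0$ in $\TT$,
this follows from \eqref{4.2} and the continuity of $F$ near $\xi_j$. Suppose
instead that $\xi_j=x_0$ in $\TT$, and that $y=g^{-1}(\xi_{j+1})$ differs
from $x_0$. Inverting $F$ near $y$, we get points $z_k'\in\CC\setminus H$
that tend to $y$ in the closed cylinder and satisfy
$f(z_k')=p(\zeta_{k,j+1})$. They tend to $H$, and their images tend to
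$z_{j+1}$, so $z_k'\to z_j$. The points $p(\zeta_{k,j})$ have the same images
and the same limit. As $f$ is injective near $z_j\neq0$, we have
$z_k'=p(\zeta_{k,j})$ for large $k$. Hence $y=x_0$, a contradiction. This
proves the claim.

By Proposition \ref{p3.4}, the orbit $(\xi_j)$ meets $x_0$ at most once in
$\TT$. Passing to a further iterate, we may assume that it never does. Then
$\xi_{j+1}=F(\xi_j)$ in $\RR$ for all $j$. Write $\xi_j=k_j+e_j$, with
$k_j\in\ZZ$ and $e_j\in(x_0,x_0+1)$. By \eqref{3.6},
$\xi_{j+1}=G(e_j)+2k_j$. Therefore
\beq
k_{j+1}=2k_j+\varepsilon_0(e_j),\qquad
e_{j+1}=G(e_j)-\varepsilon_0(e_j).
\label{4.11}
\eeq
The second identity gives $\varepsilon_i(e_j)=\varepsilon_0(e_{i+j})$ for all
$i,j\ge0$. The first, together with \eqref{4.10}, gives
\beq
t=\lim_{j\to\infty}2^{-j}k_j
=k_0+\ell+\sum_{j\ge0}\frac{\varepsilon_0(e_j)-\ell}{2^{j+1}}.
\label{4.12}
\eeq
Every block of length $n$ in this binary expansion belongs to $\Cal{W}_n$, so
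$t\in\Cal{C}$.
\qed

\noindent{\it Proof of Theorem \ref{t1.3}.\ }
Set $\Cal{E}=S(A)$, in the notation of \eqref{1.5}. By Proposition \ref{p4.3}
and \eqref{4.9}, $A$ contains no rational angle. The orbit of a rational
angle is a finite set of rational angles, so $\Cal{E}$ contains none either.

Let $\nu$ be an invariant probability measure carried by $A$. Proposition
\ref{p4.3} and \eqref{1.4} give $\nu(\Cal{C})=1$, so $\nu$ has entropy zero.
It follows that
\beq
h_{\rm top}(D|_{A^\delta})\to0\quad\text{as }\delta\to0.
\label{4.13}
\eeq
Indeed, otherwise the variational principle gives invariant measures on the
sets $A^\delta$ whose entropies are bounded away from $0$. Entropy is upper
semicontinuous for the expanding map $D$, so a weak limit would be a measure
on $A$ of positive entropy (see \cite{Wal}, Chapter 8). By a theorem of
Furstenberg (\cite{Fur}, Proposition III.1), a closed forward invariant set
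$E$ has Hausdorff dimension $h_{\rm top}(D|_E)/\log2$. Thus \eqref{1.6} and
\eqref{4.13} show that $\Cal{E}$ has dimension zero.

Now take $t\notin\Cal{E}$. Since $P\subset H$, we have $A_P\subset A$, and
Theorem \ref{t1.1} shows that $I_t$ is a single point $z$. If the orbit of
$z$ entered $H$, then $D^n(t)$ would lie in $A$ for all large $n$, by
\eqref{1.2}. So this orbit avoids $H$. By Proposition \ref{p4.2}, $z$ lies in
no other impression.

Finally, for small $\delta>0$, consider
\beq
N_\delta=\bigcup_{|s-t|\le\delta}I_s.
\label{4.14}
\eeq
This is a continuum, being the decreasing intersection of the closures of the
connected sets $b(\{w\in\HH:\dist(w,[t-\delta,t+\delta])<\varepsilon\})$. By
\eqref{1.2}, it shrinks to $z$ as $\delta\to0$. The union of the $I_s$ with
$\dist(s,t)\ge\delta$ is compact and omits $z$, and its complement in
$\Cal{J}$ lies in $N_\delta$. So $N_\delta$ is a neighborhood of $z$ in
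$\Cal{J}$, and $\Cal{J}$ is connected im kleinen at $z$.
\qed

\noindent{\it Proof of Corollary \ref{c1.4}.\ }
By Theorem \ref{t1.3}, $I_0$ consists of the landing point of the ray of
angle $0$. This is a repelling fixed point, so $I_0$ omits the Cremer point.
Every repelling periodic point is the landing point of a ray of rational
angle (\cite{Mil}, \S18), so Theorem \ref{t1.3} applies to it.
\qed

\noindent{\it Proof of Corollary \ref{c1.5}.\ }
A continuum is decomposable if it has a cut point, or a proper subcontinuum
with nonempty interior. So both conclusions hold if $f$ has an irrationally
neutral fixed point, by Theorem \ref{t1.3}. They also hold if $\Cal{J}$ is
locally connected. That is the case when $f$ has an attracting or parabolic
cycle in $\CC$, by a theorem of Douady and Hubbard \cite{DH}.

In the remaining case, $0\in\Cal{J}$ and both fixed points are repelling. Let
$\beta$ be the landing point of the ray of angle $0$, and let $\alpha$ be the
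other fixed point. We use the standard facts about the rays at $\alpha$
recalled in \cite{Mil2}. At least two rays land there, so $\alpha$ is a cut
point and $\Cal{J}$ is decomposable.

These rays divide the plane into sectors. The sector that contains $\beta$
corresponds to an interval of angles $(t_-,t_+)\ni0$, and it omits $c$. The
branch of $f^{-1}$ fixing $\beta$ maps it onto the sector with vertex
$-\alpha$ and angles $(t_-/2,t_+/2)$. If we truncate by an equipotential, the
image is relatively compact in the domain. By the Schwarz lemma, the iterated
images shrink to $\beta$. Each of them contains a set $Q(0,\varepsilon)$, so
$I_0=\{\beta\}$.

If $\beta\notin P$, then $A_P\neq\TT$, and Theorem \ref{t1.1} applies. If
$\beta\in P$, then $f$ is not renormalizable. For otherwise $P$ would lie in
a cycle of small filled Julia sets of period at least $2$, and these omit
$\beta$ (\cite{McM}, Chapter 7). Yoccoz's theorem (see \cite{Mil2}) states
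that a non-renormalizable quadratic polynomial with connected Julia set and
both fixed points repelling has locally connected Julia set. This completes
the proof.
\qed

\appendix
\section{Examples}\label{sa}

The following examples indicate the scope of Theorem \ref{t1.3}. In each,
$f$ has a fixed point $\alpha$ with multiplier $e^{2\pi i\theta}$.

\medskip\noindent
{\bf Example 1.} Suppose $\alpha$ is a Cremer point. Then $\Cal{J}$ is not
locally connected, so some $I_t$ is not a point. Since $f(I_s)=I_{2s}$ for
every $s$, the same is true for all iterated preimages of $t$ under $D$. Thus
the angles with nontrivial impression are dense in $\TT$, although by Theorem
\ref{t1.3} they form a set of dimension zero. In particular, one cannot take
$\Cal{E}=\emptyset$.

\medskip\noindent
{\bf Example 2.} There are values of $\theta$ for which $\alpha$ has a Siegel
disk whose boundary omits the critical point, and then $\Cal{J}$ is not
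locally connected; see \cite{Dou}. These maps lie outside the scope of
\cite{Pet} and \cite{PZ}. Theorem \ref{t1.3} shows that their Julia sets are
still connected im kleinen at every repelling periodic point, and at almost
every point for the measure of maximal entropy.

\medskip\noindent
{\bf Example 3.} If $\theta$ is the golden mean, $\Cal{J}$ is locally
connected by \cite{Pet}, so every impression is a point. The set
$\Cal{E}=S(A)$ is nevertheless nonempty, since it contains $A$. So membership
in $\Cal{E}$ does not force a nontrivial impression. For general $\theta$,
our method does not decide which angles in $\Cal{E}$ have one.

\end{document}
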